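\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{discussion}[equation]{Discussion}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}

\title{Commutator ideals and Knutson ideals}
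\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the singularities of the variety defined by a sum of $g$ commutators of generic $n\times n$ matrices and ask when its ideal is Knutson. For $g\ge2$ we show, by treating the entries one antidiagonal at a time, that the ideal is of K\"onig type and hence Knutson. We deduce that these varieties, and the varieties of $\GL_n$-representations of surface groups of genus at least two, are strongly $F$-regular in every positive characteristic.

For $g=1$ we find an obstruction. The commuting variety does not have rational singularities for $n\ge21$, and its ideal has no square-free initial ideal for $n\ge22$. The variety of pairs with diagonal commutator is not $F$-pure for $n\ge12$, in any positive characteristic. This disproves a conjecture of Kadyrsizova.
\end{abstract}

\maketitle

\section{Introduction}

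Let $X_1,Y_1,\dots,X_g,Y_g$ be generic $n\times n$ matrices, and let $I_{g,n}$ be the ideal generated by the entries of
\[
[X_1,Y_1]+\dots+[X_g,Y_g].
\]
The zero set of $I_{1,n}$ is the commuting variety $C_n$. It is irreducible of dimension $n^2+n$ by Motzkin--Taussky \cite{MT} and Gerstenhaber \cite{Ger}. Its singularities have been studied for a long time; see \cite{Pop} for background. Ginzburg \cite{Gin} proved that its normalization is Cohen--Macaulay in characteristic zero. Recently Sempliner and Yang \cite{SY} proved that the commuting scheme itself is normal and Cohen--Macaulay. This leaves the question of whether its singularities are rational.

In positive characteristic the corresponding questions were studied by Kadyrsizova \cite{Kad}. She considered the ideal $J_n$ generated by the off-diagonal entries of $[X,Y]$. It is a complete intersection, and $C_n$ is one of its components \cite{Knu05,You}. She proved that $J_3$ defines an $F$-pure ring and conjectured the same for every $J_n$, which would make every $C_n$ $F$-pure. Ideals generated by the diagonal or the antidiagonal of the commutator are treated in \cite{KY,Cha}.

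For $g\ge2$ more is known in characteristic zero. Aizenbud and Avni \cite{AA} proved that $I_{g,n}$ defines a variety with rational singularities once $g$ exceeds an absolute constant. Budur \cite{Bud} proved this for all $g\ge2$, and did the same for representation varieties of surface groups. See \cite{GH,HSS,Ver} for other groups and for quivers. By reduction, these results give $F$-rationality only for primes that are large in terms of $n$.

We approach the case $g\ge2$ with a method that Koley, Kotal and Veer \cite{KKV} used for polyomino ideals. They choose polynomials, indexed by cells or by antidiagonals, whose initial terms are square-free and pairwise coprime. The ideal in question is then a Knutson ideal for the product of these polynomials. Among other things, this gives a square-free initial ideal and a Frobenius splitting.

We show that one commutator provides such initial terms for the entries on every second antidiagonal, so that two commutators provide them for all entries (Theorem~\ref{thm:knutson}). The variables left unused then give strong $F$-regularity of $I_{g,n}$ for all $g\ge2$, all $n$ and all primes (Theorem~\ref{thm:regular}). The same follows for representation varieties of surface groups (Corollary~\ref{cor:surface}). This extends Budur's theorem to every characteristic.

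One may hope that a better choice of initial terms would handle a single commutator. We prove that no choice can (Theorem~\ref{thm:commuting}). If an ideal is Knutson, then its canonical forms have at worst simple poles along any divisor lying over its variety. We write down a canonical form on $C_n$, using a determinant indexed by the first antidiagonals of $\mathbb N^2$, which has a pole for $n\ge21$ and a multiple pole for $n\ge22$. So \emph{the commuting variety does not have rational singularities for $n\ge21$}. The same divisor shows that \emph{Kadyrsizova's conjecture fails for every $n\ge12$ and every prime}. We do not claim that these bounds on $n$ are optimal.

Several ingredients come from earlier work. Degenerating a commutator by weights goes back to \cite{AA} and was refined in \cite{GH}; a related device is the positive matching decomposition of \cite{CW}. The induction over local quivers follows Crawley-Boevey \cite{CB} and Budur \cite{Bud}. The determinants in Section~\ref{sec:commuting} are those of Haiman \cite{Hai}. An earlier sign that large commuting schemes behave badly is the reducibility of their jet schemes, found by Sethuraman and \v{S}ivic \cite{SS}.

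Section~\ref{sec:prelim} fixes notation and lists the results we quote. Section~\ref{sec:knutson} constructs the initial terms, and Section~\ref{sec:regular} proves strong $F$-regularity. Section~\ref{sec:commuting} deals with a single commutator.

\section{Preliminaries}\label{sec:prelim}

Throughout, $K$ is an algebraically closed field.

\subsection{Commutator ideals}

Our induction needs quivers with several vertices. Let $Q$ be a quiver and let $d=(d_v)$ be a vector of positive integers indexed by its vertices. To an arrow $a\colon u\to v$ attach generic matrices $X_a$ and $Y_a$ of sizes $d_v\times d_u$ and $d_u\times d_v$. Let $S$ be the polynomial ring in their entries, with homogeneous maximal ideal $\m$. Put
\[
\mu_v=\sum_{a\text{ ends at }v}X_aY_a-\sum_{a\text{ starts at }v}Y_aX_a .
\]
Let $I(Q,d)$ be the ideal generated by the entries of all $\mu_v$, and let $R(Q,d)=S/I(Q,d)$. One vertex with $g$ loops gives $I_{g,n}$. The closed points of $\Spec R(Q,d)$ are the modules of dimension vector $d$ over the preprojective algebra of $Q$. The group $G_d=\prod_v\GL_{d_v}$ acts on them by change of basis.

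Fix a vertex $v_0$. Since $\sum_v\tr\mu_v=0$, the ideal $I(Q,d)$ is generated by
\[
\mathcal G=\{(\mu_v)_{ij}:(i,j)\ne(d_v,d_v)\}\cup\{\tr\mu_v:v\ne v_0\}.
\]
This set has $\sum_vd_v^2-1$ elements.

\begin{definition}
A quiver is \emph{dense} if it has at least two loops at each vertex, and any two distinct vertices are joined by at least two arrows, in either direction.
\end{definition}

We will use that $J_n$ is a complete intersection in every characteristic \cite{Knu05,You}; see also \cite{Kad}.

\subsection{Knutson ideals}

Let $f$ be a polynomial whose initial term is square-free for some monomial order. Following \cite{CV}, let $\mathcal C_f$ be the smallest family of ideals that contains $(f)$ and is closed under sums, intersections and colons by arbitrary ideals. Its members are the \emph{Knutson ideals} of $f$. They have square-free initial ideals \cite{Knu09,Sec}.

An ideal of height $h$ is \emph{of K\"onig type} if $h$ of its minimal homogeneous generators have initial terms forming a regular sequence \cite{HHM}. We need the complete intersection case of \cite[Proposition 3.2]{KKV}.

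\begin{lemma}\label{lem:konig}
Let $f_1,\dots,f_h$ be homogeneous polynomials of positive degree with square-free, pairwise coprime initial terms, and let $f=f_1\cdots f_h$. Then $f_1,\dots,f_h$ is a regular sequence and a Gr\"obner basis, and $(f_1,\dots,f_h)\in\mathcal C_f$.
\end{lemma}

\begin{proof}
The first two assertions follow from Buchberger's criterion. The initial term of $f$ is square-free and $(f_i)=(f):(f/f_i)$. So each $(f_i)$ lies in $\mathcal C_f$, and so does their sum.
\end{proof}

\subsection{$F$-singularities}\label{sub:F}

Let $K$ have characteristic $p>0$, and write $q=p^e$. We say that a ring $R$ \emph{splits along} $c$ if, for some $e\ge1$, the map $R\to F^e_*R$ sending $1$ to $c$ splits. The ring is \emph{strongly $F$-regular} if it splits along every element outside its minimal primes. Strongly $F$-regular rings are normal, $F$-rational and $F$-pure. Rings that are $F$-rational or $F$-pure are $F$-injective, and $F$-injective rings are reduced. We quote four further facts.

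\begin{enumerate}
\item[(F1)] Let $(A,\m)$ be the local ring of a smooth variety at a closed point. Let $f_1,\dots,f_h\in\m$ be a regular sequence with product $f$. Then $A/(f_1,\dots,f_h)$ splits along $c$ if and only if $cf^{q-1}\notin\m^{[q]}$ for some $q$. The same holds in a polynomial ring when all the data are homogeneous \cite{Fed,Gla}.

\item[(F2)] If $R$ splits along $c$ and $R_c$ is strongly $F$-regular, then so is $R$. The strongly $F$-regular locus is open \cite{HH}.

\item[(F3)] If $I$ has a square-free initial ideal, then $S/I$ is $F$-injective \cite{KV}.

\item[(F4)] Let $R$ be a reduced equidimensional $K$-algebra of finite type and dimension $N$. Its canonical module $\omega_R$ satisfies $(S_2)$ and agrees with $\Omega^N$ on the smooth locus, so its elements are rational $N$-forms. The Cartier operator $\kappa$ preserves $\omega_R$ and is dual to Frobenius on top local cohomology. Hence $\kappa$ is surjective on $\omega_R$ if $R$ is $F$-injective. If $R$ is an $F$-rational domain, then $\omega_R$ has no nonzero proper $\kappa$-stable submodule \cite{Smi}.
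\end{enumerate}

In characteristic zero, if $R$ has rational singularities, then every element of $\omega_R$ is regular on a resolution of $\Spec R$.

\section{Sums of two commutators are Knutson}\label{sec:knutson}

This section constructs the initial terms. The characteristic of $K$ is arbitrary.

\begin{theorem}\label{thm:knutson}
Let $Q$ be a dense quiver. There is a monomial order for which the elements of $\mathcal G$ have square-free, pairwise coprime initial terms. Thus $I(Q,d)$ is a complete intersection of K\"onig type and a Knutson ideal. In particular this holds for $I_{g,n}$ whenever $g\ge2$.
\end{theorem}

We first treat one commutator.

\begin{discussion}\label{disc:weights}
Let $X=(x_{ij})$ and $Y=(y_{ij})$ be generic $n\times n$ matrices, and let $s\in\{1,\frac12\}$. The \emph{weights of shift $s$} are
\[
w(x_{ij})=-(i-j-s)^2,\qquad w(y_{ij})=-(i-j+s)^2 .
\]
We break ties with the second weight $w'(x_{ij})=w'(y_{ij})=i+j$.

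Fix a position $(i,j)$ and put $m=(i+j)/2$. Completing the square gives
\begin{equation}\label{eq:squares}
\begin{aligned}
w(x_{ik}y_{kj})&=-\tfrac12(i-j)^2-2(k-m+s)^2,\\
w(y_{ik}x_{kj})&=-\tfrac12(i-j)^2-2(k-m-s)^2 .
\end{aligned}
\end{equation}
We say that $(i,j)$ is \emph{served} by the shift $s$ if $m+s$ is an integer. So the shift $1$ serves the antidiagonals with $i+j$ even, and the shift $\frac12$ serves those with $i+j$ odd.
\end{discussion}

\begin{lemma}\label{lem:entry}
Let $(i,j)\ne(n,n)$. If $(i,j)$ is not served by $s$, then every monomial of $[X,Y]_{ij}$ has weight less than $-\frac12(i-j)^2$. If it is served, then
\begin{equation}\label{eq:binomial}
\ini_w[X,Y]_{ij}=x_{i,m-s}\,y_{m-s,j}-y_{i,m+s}\,x_{m+s,j},
\end{equation}
where the first term is omitted when $m-s=0$. This form has weight $-\frac12(i-j)^2$, and its second term has the larger $w'$-weight. The monomials $y_{i,m+s}x_{m+s,j}$ belonging to distinct served positions are coprime.
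\end{lemma}

\begin{proof}
By \eqref{eq:squares}, the value $-\frac12(i-j)^2$ is an upper bound for the weights. It is attained only by $k=m-s$ in the first line and by $k=m+s$ in the second. For a served position other than $(n,n)$ we have $1\le m+s\le n$, so the second monomial is present. The two monomials have $w'$-weights $i+j+2(m-s)$ and $i+j+2(m+s)$, so they do not cancel.

Finally, each of the variables $y_{i,m+s}$ and $x_{m+s,j}$ determines $m$ and one of $i,j$. Hence it determines the position.
\end{proof}

By Lemma~\ref{lem:konig}, the entries of a single commutator at any set of positions other than $(n,n)$, with $i+j$ of fixed parity, already generate a Knutson ideal.

\begin{proof}[Proof of Theorem~\ref{thm:knutson}]
At each vertex choose two loops. Give one of them the weights of shift $1$ and the other the weights of shift $\frac12$. For every $v\ne v_0$ choose an arrow $a_v$ joining $v$ and $v_0$.

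Let $L=2+\max_vd_v^2$. Give $(X_{a_v})_{11}$ and $(Y_{a_v})_{11}$ the weight $1-L$, and all remaining variables the weight $-L$. Put $w'=0$ outside the chosen loops. Compare monomials by degree, then by $w$, then by $w'$, and then by any fixed monomial order.

Consider $(\mu_v)_{ij}$ with $(i,j)\ne(d_v,d_v)$. Its monomials that do not come from the two chosen loops have weight at most $2-2L<-\frac12(i-j)^2$. Exactly one of the chosen loops serves $(i,j)$. By Lemma~\ref{lem:entry}, the initial monomial is $y_{i,m+s}x_{m+s,j}$ in the variables of that loop.

Now consider $\tr\mu_v$ with $v\ne v_0$. Loops contribute nothing to it, and $a_u$ is not incident to $v$ when $u\ne v$. So its initial monomial is $(X_{a_v})_{11}(Y_{a_v})_{11}$.

These monomials are square-free and pairwise coprime, and Lemma~\ref{lem:konig} applies.
\end{proof}

\begin{example}
Let $n=3$. Give $(X,Y)$ the shift $1$ and $(X',Y')$ the shift $\frac12$. The initial monomials of the entries of $[X,Y]+[X',Y']$ are
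\[
\begin{bmatrix}
y_{12}x_{21}&y'_{12}x'_{22}&y_{13}x_{33}\\
y'_{22}x'_{21}&y_{23}x_{32}&y'_{23}x'_{33}\\
y_{33}x_{31}&y'_{33}x'_{32}&\ast
\end{bmatrix}.
\]
The last entry is redundant because the trace is zero.
\end{example}

\section{Sums of two commutators are strongly $F$-regular}\label{sec:regular}

Here $K$ has characteristic $p>0$, and $f$ denotes the product of the elements of $\mathcal G$. We use the variables that do not divide $\ini(f)$ to pass from a Frobenius splitting to strong $F$-regularity.

\begin{theorem}\label{thm:regular}
If $Q$ is dense, then $R(Q,d)$ is strongly $F$-regular. In particular, $S/I_{g,n}$ is strongly $F$-regular for all $g\ge2$, all $n$ and all $p$.
\end{theorem}

The proof needs three lemmas. The first finds an invariant along which the ring splits.

\begin{lemma}\label{lem:h}
Suppose that $d_v=n\ge2$, and let $(X,Y)$ be the loop of shift $1$ at $v$. There is a homogeneous conjugation-invariant polynomial $h(X)$ that vanishes on scalar matrices and satisfies $hf^{q-1}\notin\m^{[q]}$ for all $q>\deg h$.
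\end{lemma}

\begin{proof}
The polynomials $(T-a)^n$, $a\in K$, form a closed subset of the space of monic polynomials of degree $n$, since they are the image of a finite map. This subset is stable under scaling of the roots. It does not contain the characteristic polynomial of $\diag(0,1,0,1,\dots)$. So there is a homogeneous $h(X)$, polynomial in the coefficients of the characteristic polynomial, that vanishes on scalars and not at $\diag(0,1,0,1,\dots)$.

A term $\prod_{i\in B}x_{i,\pi(i)}$ of a principal minor has weight $-|B|-\sum_{i\in B}(i-\pi(i))^2$. Therefore
\[
\ini_w(h)=h(\diag(x_{11},\dots,x_{nn})).
\]

For $k\ge3$, replace the coordinate $x_{kk}$ by $z_k=x_{kk}-x_{k-2,k-2}$. All the $x_{kk}$ have weight $-1$, so this change respects $w$. It also preserves $\m^{[q]}$. By \eqref{eq:binomial}, the diagonal entries of $X$ occur in the $w$-initial form of an element of $\mathcal G$ only at the positions $(k-2,k)$. There the initial form is $-y_{k-2,k}z_k$.

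Redefine $w'$ on the diagonal coordinates by $w'(x_{11})=w'(x_{22})=1$ and $w'(z_k)=0$, and form a monomial order as before. The initial monomials of $\mathcal G$ are unchanged, except that $z_k$ replaces $x_{kk}$. So $\ini(f)$ is square-free and involves neither $x_{11}$ nor $x_{22}$.

Setting all $z_k=0$ in $\ini_w(h)$ gives $h(\diag(x_{11},x_{22},x_{11},x_{22},\dots))$, which is nonzero. Hence $\ini(h)$ is a monomial in $x_{11}$ and $x_{22}$. For $q>\deg h$, every exponent in $\ini(hf^{q-1})$ is thus less than $q$.
\end{proof}

\begin{lemma}\label{lem:cone}
Let $(A,\m)$ be the local ring of a smooth variety at a closed point, and let $f_1,\dots,f_h\in\m$. Suppose that their forms of lowest degree $f_1^*,\dots,f_h^*$ are a regular sequence defining a strongly $F$-regular ring. Then $A/(f_1,\dots,f_h)$ is strongly $F$-regular.
\end{lemma}

\begin{proof}
The $f_i$ are a regular sequence, and the $f_i^*$ generate the ideal of the tangent cone. The ring of the tangent cone is graded and normal, so it is a domain.

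A nonzero element of $A/(f_1,\dots,f_h)$ has a lift $c$ whose lowest form $c^*$ is nonzero on the tangent cone. By (F1), $c^*(f_1^*\cdots f_h^*)^{q-1}$ lies outside the ideal of $q$-th powers of the variables, for some $q$. This product is the lowest form of $c(f_1\cdots f_h)^{q-1}$, which therefore lies outside $\m^{[q]}$. Now apply (F1) again.
\end{proof}

The next lemma is the tangent cone version of the local description in \cite{CB}. We include a proof because $p$ is arbitrary.

\begin{lemma}\label{lem:local}
Let $Q$ be dense. Let $M=\bigoplus_iS_i^{m_i}$ be a semisimple point of $\Spec R(Q,d)$, with the $S_i$ simple and pairwise non-isomorphic. There is a dense quiver $Q_M$ with the following property. Near $M$, the ideal $I(Q,d)$ has generators whose lowest forms are a regular sequence defining a polynomial ring over $R(Q_M,(m_i))$.
\end{lemma}

\begin{proof}
The space $\mathcal V$ of all tuples $(X_a,Y_a)$ carries the symplectic form
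\[
\Omega(u,u')=\sum_a\bigl(\tr X_aY'_a-\tr Y_aX'_a\bigr).
\]
Let $\g$ be the Lie algebra of $G_d$. For $\xi\in\g$ put $\mu_\xi=\sum_v\tr(\xi_v\mu_v)$. The ideal is generated by the $\mu_\xi$, with $\xi$ running through a basis of $\g/K\cdot1$, and
\[
\mu_\xi(M+u)=\Omega(\xi\cdot M,u)+\mu_\xi(u).
\]
The linear part vanishes exactly when $\xi\in\End(M)$. Choose the basis so that it extends a basis of $\End(M)/K\cdot1$. The other basis elements then have independent linear parts, which cut out $(\g M)^\perp$. This subspace contains $\g M$, because the orbit of $M$ lies in the zero set.

The decomposition of $M$ gives
\[
(\g M)^\perp/\g M=\bigoplus_{i,j}\Hom(K^{m_i},K^{m_j})\otimes N_{ij}.
\]
Here $N_{ij}$ is the middle cohomology of the three-term complex obtained from $\g\to\mathcal V\to\g^*$ by taking maps from $S_i$ to $S_j$. The form $\Omega$ pairs $N_{ij}$ perfectly with $N_{ji}$, and it is alternating on $N_{ii}$. For $\xi\in\End(M)=\prod_i\End(K^{m_i})$ and $u=\sum_\lambda A_\lambda\otimes\nu_\lambda$ we have
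\[
\mu_\xi(u)=\sum_{\lambda,\lambda'}\tr(\xi A_\lambda A_{\lambda'})\,\Omega(\nu_\lambda,\nu_{\lambda'}).
\]
So the restrictions of these quadrics to $(\g M)^\perp$ descend to the quotient. Choose symplectic bases of the $N_{ii}$ and dual bases of $N_{ij}$ and $N_{ji}$. The quadrics then generate $I(Q_M,(m_i))$, where $Q_M$ has $\frac12\dim N_{ii}$ loops at $i$ and $\dim N_{ij}$ arrows between $i$ and $j$.

Let $e_i$ be the dimension vector of $S_i$. The outer cohomology groups of the complex have dimension $\delta_{ij}$ by Schur's lemma. Hence $\dim N_{ij}=2\delta_{ij}-(e_i,e_j)$, where
\[
(e,e')=2\sum_ve_ve'_v-\sum_{a\colon u\to v}(e_ue'_v+e_ve'_u).
\]
Since $Q$ is dense, $(e_i,e_j)\le-2\bigl(\sum_ve_{i,v}\bigr)\bigl(\sum_ve_{j,v}\bigr)\le-2$. So $Q_M$ is dense. By Theorem~\ref{thm:knutson}, the $\dim\End(M)-1$ quadrics are a regular sequence on $(\g M)^\perp$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
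Write $R=R(Q,d)$. We use induction on $\sum_vd_v^2$, over all dense quivers at once.

Suppose first that every $d_v$ equals $1$. For $v\ne v_0$ choose a second arrow $b_v\ne a_v$ joining $v$ and $v_0$, and put $h=\prod_vX_{b_v}$. Then $\ini(hf^{p-1})\notin\m^{[p]}$, so $R$ splits along $h$ by (F1). After inverting $h$, the equation $\tr\mu_v=0$ can be solved for $Y_{b_v}$, which occurs in no other element of $\mathcal G$. So $R_h$ is regular, and (F2) applies.

Now suppose that some $d_v\ge2$, and take $h$ from Lemma~\ref{lem:h}. Again $R$ splits along $h$, so it suffices to show that $R_h$ is strongly $F$-regular. The locus where this fails is closed and $G_d$-stable. The orbit closure of a module contains its semisimplification, and $h$ is constant on this closure. So it is enough to consider a semisimple point $M$ with $h(M)\ne0$.

At such a point $X$ is not scalar. Hence $\End(M)\ne\g$, that is, $\sum_im_i^2<\sum_vd_v^2$. By induction $R(Q_M,(m_i))$ is strongly $F$-regular. By Lemmas~\ref{lem:local} and~\ref{lem:cone}, so is the local ring of $R$ at $M$.
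\end{proof}

\begin{corollary}\label{cor:surface}
Let $\Gamma$ be the fundamental group of a closed orientable surface of genus $g\ge2$. Then $\Hom(\Gamma,\GL_n)$ is strongly $F$-regular for all $n$ and all $p$.
\end{corollary}

\begin{proof}
As above, it suffices to consider a semisimple representation $\rho=\bigoplus_iS_i^{m_i}$. The scheme is a fibre of the product of commutators $\GL_n^{2g}\to\mathrm{SL}_n$, so it is locally defined by $n^2-1$ equations.

We use the standard description of these equations up to order two, as in \cite{Gol}. Their linear parts cut out $Z^1(\Gamma,\End\rho)$. The remaining $\sum_im_i^2-1$ equations restrict on this space to the components of the obstruction
\[
u\longmapsto u\cup u\in H^2(\Gamma,\End\rho)\cong\End_\Gamma(\rho)^*.
\]

Put $N_{ij}=H^1(\Gamma,\Hom(S_i,S_j))$. By Poincar\'e duality, the trace of the cup product is a perfect skew-symmetric pairing of $N_{ij}$ with $N_{ji}$. It is alternating on $N_{ii}$, also when $p=2$, because a product of commutators has determinant one. Moreover,
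\[
\dim N_{ij}=2\delta_{ij}+(2g-2)\dim S_i\dim S_j.
\]
As in Lemma~\ref{lem:local}, the quadrics therefore generate the ideal of a dense quiver. Apply Theorems~\ref{thm:knutson} and~\ref{thm:regular} and Lemma~\ref{lem:cone}.
\end{proof}

\section{Large commuting varieties are not Knutson}\label{sec:commuting}

We now show that the second commutator cannot be dispensed with. The characteristic of $K$ is again arbitrary, and $S=K[X,Y]$ for one pair of generic matrices.

\begin{theorem}\label{thm:commuting}
The following statements hold.
\begin{enumerate}
\item For $n\ge21$, the variety $C_n$ does not have rational singularities in characteristic zero, and it is not $F$-rational in positive characteristic.
\item For $n\ge22$, the variety $C_n$ is not $F$-injective in positive characteristic.
\item For $n\ge12$, the ring $S/J_n$ is not $F$-injective in positive characteristic. In particular, it is not $F$-pure.
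\item In every characteristic, $I_{1,n}$ for $n\ge22$ and $J_n$ for $n\ge12$ have no square-free initial ideal, in any linear coordinates. In particular, they are not Knutson.
\end{enumerate}
\end{theorem}

All four statements come from one divisor over $C_n$, which we construct first.

\begin{discussion}\label{disc:divisor}
Let $n\ge2$ and $N=n^2+n$. Let $G=\GL_n$, with diagonal torus $T$. Consider the dominant map
\[
\psi\colon G/T\times K^n\times K^n\to C_n,\qquad
(\gamma,x,y)\mapsto\bigl(\gamma\diag(x)\gamma^{-1},\ \gamma\diag(y)\gamma^{-1}\bigr).
\]
Its source has dimension $N$ and carries the volume form
\[
\omega_0=\omega_{G/T}\wedge dx\wedge dy,\qquad
\omega_{G/T}=\bigwedge_{i\ne j}(\gamma^{-1}d\gamma)_{ij}.
\]
The map $\psi$ is generically \'etale, as one sees at a diagonal pair with distinct $x_i$.

Put $n_1=\lfloor n/2\rfloor$ and $n_2=\lceil n/2\rceil$. On an open subset of $G$, write in block form
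\[
\gamma=\begin{pmatrix}1&U\\0&1\end{pmatrix}
\begin{pmatrix}A'&0\\0&B\end{pmatrix}
\begin{pmatrix}1&0\\V&1\end{pmatrix}
=\begin{pmatrix}A'+UBV&UB\\BV&B\end{pmatrix},
\]
with $A'\in\GL_{n_1}$ and $B\in\GL_{n_2}$. The invariant form $\det(\gamma)^{-n}d\gamma$ on $G$ becomes
\[
\pm\det(A')^{-n}\det(B)^{2n_1-n}\,dU\,dA'\,dB\,dV .
\]

Right multiplication by $\diag(\sigma,\tau)\in T$ sends $(A',B,V)$ to $(A'\sigma,B\tau,\tau^{-1}V\sigma)$. So $B_{11}$ and the $n-1$ entries in the first row and first column of $V$ are eigenfunctions, and their characters form a basis of the character group of $T$. Setting these $n$ functions equal to $1$ gives an open chart of $G/T$. On this chart, $\omega_{G/T}$ is given by the last display with their differentials omitted.

Now substitute
\[
A'=tA,\qquad x=x_0(1,\dots,1)+tx',\qquad y=y_0(1,\dots,1)+ty',
\]
where $A_{11}=1$ and $x'_1=y'_1=0$. Let $W$ be the smooth irreducible variety with coordinates $(t,U,A,B,V,x_0,y_0,x',y')$. Here $A$ and $B$ are invertible, and $t=0$ is allowed. Let $E$ be the divisor $t=0$. Then $W\setminus E$ is an open subset of the source of $\psi$.

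For a diagonal matrix $z=\diag(z^{(1)},z^{(2)})$ in block form, we have
\begin{equation}\label{eq:pole}
\gamma z\gamma^{-1}=
\begin{pmatrix}1&U\\0&1\end{pmatrix}
\begin{pmatrix}Az^{(1)}A^{-1}&0\\t^{-1}B(Vz^{(1)}-z^{(2)}V)A^{-1}&Bz^{(2)}B^{-1}\end{pmatrix}
\begin{pmatrix}1&-U\\0&1\end{pmatrix}.
\end{equation}
This has at most a simple pole along $E$. Since $X=x_0+t\gamma\diag(x')\gamma^{-1}$, and likewise for $Y$, the map $\psi$ extends to a morphism $\varphi\colon W\to C_n$.

For a rational $N$-form $\theta$ on $W$, put
\[
\ell(\theta)=1+\ord_E\theta,
\]
with $\ell(0)=\infty$. For a form on $C_n$, we apply $\ell$ to its pullback by $\varphi$. So $\ell=0$ means a simple pole and $\ell<0$ a multiple pole.

The factor $\det(A')^{-n}dA'$ is a unit times $t^{n_1^2-nn_1}\,\frac{dt}{t}\wedge dA$, and $n_1^2-nn_1=-n_1n_2$. Modulo $dt$, each of $dx$ and $dy$ contributes $t^{n-1}$. Therefore
\begin{equation}\label{eq:omega0}
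\ell(\omega_0)=2(n-1)-\lfloor n^2/4\rfloor .
\end{equation}
\end{discussion}

The next lemma gives the necessary conditions that we shall contradict. By (F3), every Knutson ideal in positive characteristic must satisfy the first one.

\begin{lemma}\label{lem:test}
Let $R$ be a reduced equidimensional quotient of $S$ having $C_n$ as a component, and let $\theta\in\omega_R$.
\begin{enumerate}
\item If $R$ is $F$-injective, then $\ell(\theta)\ge0$.
\item If $R=K[C_n]$ is $F$-rational, or has rational singularities in characteristic zero, then $\ell(\theta)\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\varphi$ is a morphism, $\ell(r\theta)\ge\ell(\theta)$ for $r\in R$. As $\omega_R$ is finitely generated, $\ell$ has a finite minimum $\ell_0$ on it.

Let the characteristic be $p>0$. The Cartier operator commutes with the generically \'etale map $\varphi$. Suppose that $\ell(\theta)$ is finite, and put $k=\lceil\ell(\theta)/p\rceil-1$. Then $\varphi^*\theta$ is $t^{pk}$ times a form regular along $E$. So its image under $\kappa$ is $t^k$ times such a form. This gives
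\[
\ell(\kappa\theta)\ge\lceil\ell(\theta)/p\rceil .
\]
If $R$ is $F$-injective, then $\kappa$ is surjective by (F4). Hence $\ell_0\ge\ell_0/p$, and so $\ell_0\ge0$.

The same inequality shows that the submodule $\{\theta:\ell(\theta)\ge1\}$ is $\kappa$-stable. It is nonzero, because some nonzero function on $C_n$ vanishes on $\varphi(E)$. In the $F$-rational case it is therefore all of $\omega_R$.

In characteristic zero, rational singularities make $\theta$ regular on a resolution of $C_n$. The map $\varphi$ lifts to this resolution at the generic point of $E$. So $\varphi^*\theta$ is regular along $E$.
\end{proof}

We next produce the forms to be tested. List the monomials in two variables along successive antidiagonals of $\mathbb N^2$:
\[
1;\quad x,\ y;\quad x^2,\ xy,\ y^2;\quad\dots
\]
Let $m_1,\dots,m_n$ be the first $n$ of them, and let $D_n$ be the sum of their degrees. Put
\[
\Delta(x,y)=\det\bigl(m_j(x_i,y_i)\bigr)_{1\le i,j\le n}.
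\]
This polynomial is nonzero and homogeneous of degree $D_n$. The set $\{m_j\}$ is closed under taking divisors. So, by column operations, $\Delta$ is unchanged when all the points $(x_i,y_i)$ are translated simultaneously.

\begin{lemma}\label{lem:eta}
There is $\eta\in\omega_{K[C_n]}$ with $\psi^*\eta=\pm\Delta\,\omega_0$. It satisfies
\[
\ell(\eta)=D_n+2(n-1)-\lfloor n^2/4\rfloor .
\]
\end{lemma}

\begin{proof}
Let $C^X\subset C_n$ be the open set where $X$ has a cyclic vector. On it, $Y=\sum_{k=0}^{n-1}b_kX^k$ for unique regular functions $b_k$. So $C^X$ is smooth, with coordinates $(X,b)$. Let $\epsilon$ be the determinant of the matrix that expresses $m_1(X,Y),\dots,m_n(X,Y)$ in the basis $1,X,\dots,X^{n-1}$. Then
\[
\eta=\epsilon\,dX\wedge db
\]
is a regular form on $C^X$.

Let $\delta(x)$ be the Vandermonde determinant. After pulling back by $\psi$ we have
\[
\epsilon=\Delta/\delta(x),\qquad
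dX=\pm\delta(x)^2\,\omega_{G/T}\wedge dx,\qquad
dy\equiv\delta(x)\,db \pmod{dx_1,\dots,dx_n}.
\]
Hence $\psi^*\eta=\pm\Delta\,\omega_0$. Exchanging the roles of $X$ and $Y$ gives a regular form on $C^Y$ with the same pullback, up to sign. As $\psi$ is generically \'etale, $\eta$ is regular on $C^X\cup C^Y$.

We claim that the complement of $C^X\cup C^Y$ has codimension at least two. Stratify $C_n$ by the Jordan type of $X$, letting the eigenvalues vary. The dimensions of the conjugacy class and of the centralizer of $X$ add up to $n^2$. So a stratum on which $X$ has $k$ distinct eigenvalues is irreducible of dimension $n^2+k$.

If $k\ge n-1$ and $X$ has no cyclic vector, then $X$ is diagonalizable with exactly one double eigenvalue. This stratum has codimension one, and it meets $C^Y$. The claim follows. Since the canonical module satisfies $(S_2)$, it contains $\eta$.

Finally, $\Delta(x,y)=t^{D_n}\Delta(x',y')$ on $W$, and $\Delta(x',y')$ does not vanish identically on $E$. The formula for $\ell(\eta)$ now follows from \eqref{eq:omega0}.
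\end{proof}

Write $c=[X,Y]$. The canonical module of the complete intersection $S/J_n$ is generated by the residue form
\[
\zeta=\frac{dX\wedge dY}{\bigwedge_{i\ne j}dc_{ij}} .
\]

\begin{lemma}\label{lem:zeta}
The variety $C_n$ is a generically reduced component of $\Spec S/J_n$, and
\[
\ell(\zeta)\le3(n-1)-\lfloor n^2/4\rfloor .
\]
\end{lemma}

\begin{proof}
First consider the point $(\diag(x),\diag(y))$, with the $x_i$ distinct. There $dc_{ii}=0$, and
\[
dc_{ij}=(x_i-x_j)\,dY_{ij}-(y_i-y_j)\,dX_{ij}\qquad(i\ne j).
\]
These differentials are independent, which proves the first assertion. On $C_n$ we have $dX_{ij}=(x_j-x_i)(\gamma^{-1}d\gamma)_{ij}$ at this point. Hence $\psi^*\zeta=\pm\omega_0$ there.

Now conjugate by $\gamma$. The form $dX\wedge dY$ is invariant. The form $\bigwedge_{i\ne j}dc_{ij}$ is multiplied by the minor of $\Ad\gamma$ on the off-diagonal matrices. Since $\det\Ad\gamma=1$, Jacobi's identity for complementary minors equates this with the minor of $\Ad\gamma^{-1}$ on the diagonal matrices. The latter is $\det P$, where
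\[
P_{ki}=(\gamma^{-1})_{ki}\gamma_{ik}=(\gamma E_{kk}\gamma^{-1})_{ii}
\]
and the $E_{kk}$ are matrix units. Thus $\psi^*\zeta=\pm\omega_0/\det P$.

By \eqref{eq:pole}, the entries of $P$ have at most simple poles along $E$. The rows of $P$ add up to $(1,\dots,1)$, so $\ord_E\det P\ge-(n-1)$. Combine this with \eqref{eq:omega0}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:commuting}]
There are $21$ monomials of degree at most $5$, so
\[
D_{21}=2\cdot1+3\cdot2+4\cdot3+5\cdot4+6\cdot5=70 .
\]
For $n=21$, Lemma~\ref{lem:eta} gives $\ell(\eta)=70+40-110=0$.

When $n$ is replaced by $n+1$, the value of $\ell(\eta)$ changes by $\deg m_{n+1}+2-\lceil n/2\rceil$. If $\deg m_{n+1}=j$, then $j(j+1)/2\le n$, so $j<\sqrt{2n}$. The change is therefore negative for all $n\ge21$. Thus $\ell(\eta)<0$ for $n\ge22$. Statements (1) and (2) follow from Lemma~\ref{lem:test}.

For $n\ge12$ we have $3(n-1)<\lfloor n^2/4\rfloor$, so $\ell(\zeta)<0$ by Lemma~\ref{lem:zeta}. If $S/J_n$ were $F$-injective, it would be reduced, and this would contradict Lemma~\ref{lem:test}. This proves (3).

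For (4), let the characteristic first be positive. An ideal with a square-free initial ideal is radical, and it defines an $F$-injective ring by (F3). This contradicts (2) or (3).

In characteristic zero, the change of coordinates and a Gr\"obner basis are defined over a finitely generated $\mathbb Z$-subalgebra of $K$. After reduction modulo a general maximal ideal of this subalgebra, the initial ideal is unchanged. This reduces (4) to positive characteristic.
\end{proof}

\begin{remark}
At a general point of $E$, the matrices $X$ and $Y$ are nonzero scalars plus square-zero matrices, and so they are invertible. Hence the proofs of (1) and (2) also apply to the variety of commuting pairs in $\GL_n$. Together with Corollary~\ref{cor:surface}, this shows that for a closed orientable surface of genus $g\ge1$ and any prime $p$, the variety $\Hom(\Gamma,\GL_n)$ is $F$-rational for all $n$ if and only if $g\ge2$.
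\end{remark}

\begin{remark}
For $n=20$ we have $\ell(\eta)=3$, and for $n=11$ the bound in Lemma~\ref{lem:zeta} is $0$. So these computations give no obstruction below the stated ranges. We have not determined the least $n$ for which $C_n$ fails to have rational singularities, nor the least $n$ for which $S/J_n$ fails to be $F$-pure.
\end{remark}

\end{document}
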